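# On Stein surfaces embedded in $\mathbb C^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** A closed complex hypersurface in $\mathbb C^3$ is a Stein surface with $c_1=0$. We show that every Stein surface with $c_1=0$ is diffeomorphic to such a hypersurface. In particular, uncountably many exotic $\mathbb R^4$'s are zero sets of entire functions of three variables. A compact Stein surface with $c_1=0$ is deformation equivalent to the part of an algebraic surface inside the unit ball.

## 1 Introduction

By a *hypersurface* in $\mathbb C^{n+1}$ we mean a closed connected complex submanifold of dimension $n$. A hypersurface is Stein. It has a global defining function $F$, and the residue of $dz_0\wedge\dots\wedge dz_n/F$ trivializes its canonical bundle. For a Stein surface, triviality of the canonical bundle, triviality of the complex tangent bundle, and the condition $c_1=0$ are all equivalent.

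It is an old problem, going back to Forster [13], whether every Stein manifold with trivial tangent bundle is biholomorphic to a hypersurface. The topological form of this problem asks which smooth manifolds underlie hypersurfaces. For $n=1$, Černe and Forstnerič [8] treated finite topology, and Alarcón and López proved:

**Theorem 1.1** [2]. *Every connected open orientable surface is diffeomorphic to a hypersurface in $\mathbb C^2$.*

A *Stein domain* is a compact component of a regular sublevel set of a strictly plurisubharmonic function. It carries a Weinstein structure, unique up to homotopy. A diffeomorphism between Weinstein domains is a *deformation equivalence* if it matches their structures up to Weinstein homotopy. For Stein domains this amounts to a homotopy through Stein structures [9]. We solve the topological problem for $n=2$:

**Theorem 1.2.** *Let $X$ be a connected Stein surface with $c_1(X)=0$. There are entire functions $A,B$ on $\mathbb C^2$ such that*
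$$V=\{(x,t,s)\in\mathbb C^3\mid x^3+A(t,s)\,x+B(t,s)=0\}$$
*is nonsingular, and there is a diffeomorphism $f\colon X\to V$. Moreover, $X$ and $V$ are exhausted by Stein domains $W_n$ and $V_n$ such that $f$ restricts to a deformation equivalence $W_n\to V_n$ for every $n$.*

**Corollary 1.3.** *Let $M$ be a connected open 4-manifold.*

1. *If $M$ is smooth, it is diffeomorphic to a hypersurface in $\mathbb C^3$ if and only if it has a Stein structure with $c_1=0$.*
2. *$M$ is homeomorphic to a hypersurface in $\mathbb C^3$ if and only if it is the interior of a spin handlebody, possibly infinite, with handles of index at most 2.*

*Uncountably many pairwise non-diffeomorphic hypersurfaces in $\mathbb C^3$ are homeomorphic to $\mathbb R^4$.*

The compact version holds with polynomials.

**Theorem 1.4.** *A Stein domain $W$ of complex dimension two has $c_1(W)=0$ if and only if it is deformation equivalent to $V\cap B^6$, where $V\subset\mathbb C^3$ is a nonsingular algebraic surface transverse to the boundary of the unit ball $B^6$.*

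Rudolph [26] realized many 3-manifolds as transverse intersections of complex surfaces with pseudoconvex 5-spheres. Theorem 1.4 determines the connected contact manifolds that arise in this way, already for the round sphere. They are the boundaries of Stein domains with $c_1=0$.

Our construction changes the complex structure, so it does not answer Forster's question for a fixed complex structure. Every Stein surface embeds properly in $\mathbb C^4$ [10]. Changing the Stein structure is known to remove many obstructions to holomorphic maps [14], but the double curves of a surface in $\mathbb C^3$ cannot be removed by general position. Loi and Piergallini [22] presented Stein domains as branched covers of the bidisc, with no embedding in $\mathbb C^3$. Contact embeddings of 3-manifolds in $S^5$ were constructed in [12] and [7]. They do not provide a complex surface bounded by the 3-manifold.

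The method comes from Hirose's theorem [19] that a mapping class of an unknotted surface in $S^4$ extends exactly when it preserves the Rokhlin quadratic form. He generates the stabilizer of the form by maps that are each realized in a local model. It follows that, once one fiber is embedded so as to induce the right structure, monodromy is no obstacle to embedding a family. We apply this principle to Lefschetz fibrations. The unknotted surface is replaced by the curve $x^3+s^N=1$, and the quadratic form by a framing that refines it. The counterpart of Hirose's theorem for this curve is due to Portilla Cuadrado and Salter [23]. The condition $c_1=0$ provides a framing of the fiber, and stabilization adjusts its Arf invariant.

Three further ideas are borrowed. Fibers of torus knots were used as pages by Akbulut and Ozbagci [1]. Our use of thin neighborhoods of trees follows Rudolph's realization of quasipositive braids [25]. Shears of high degree were used to embed curves by Globevnik and Stensønes [17], and in [8].

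## 2 Some Stein domains in cubic hypersurfaces

Let $S$ be a compact connected oriented surface with nonempty boundary. A *framing* $\phi$ is a homotopy class of trivializations of $TS$. We write $\phi(c)$ for the winding number of an oriented simple closed curve $c$. We call $c$ *admissible* if it is nonseparating and $\phi(c)=0$. The rule $q(c)=\phi(c)+1 \bmod 2$ defines a quadratic form on $H_1(S;\mathbb Z_2)$ [20]. If $\partial S$ is connected, its Arf invariant is denoted by $\operatorname{Arf}(\phi)$.

A *grading* of a Weinstein domain is a homotopy class of trivializations of its canonical bundle. A Weinstein homotopy carries gradings along. An *equivalence* of graded domains is a deformation equivalence for which some such homotopy matches the gradings. Domains in hypersurfaces are graded by the residue form. This grading does not depend on the global coordinates used, since a Jacobian on $\mathbb C^3$ is null-homotopic in $\mathbb C^*$.

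Let $\mathbf c=(c_1,\dots,c_m)$ be simple closed curves on $S$, each nonzero in $H_1(S)$. We write $E(S;\mathbf c)$ for the Lefschetz fibration over the disc with fiber $S$ and these vanishing cycles, with corners rounded. It has a Weinstein structure, obtained by attaching handles to $S\times D^2$ along Legendrian lifts of the $c_i$. The open book on its boundary supports the contact structure. We use the following standard facts.

**Theorem 2.1.**

1. ([16, §6], [21]) *Suppose that the projection is holomorphic, and that the boundaries of the fibers form a regular level set of a strictly plurisubharmonic function. Then the Stein structure of the total space is homotopic to the structure above, through structures for which a regular fiber stays symplectic.*
2. ([1], [16]) *Attaching a Weinstein 1-handle amounts to attaching a 1-handle to $S$. Attaching a Weinstein 2-handle along a Legendrian curve on a page amounts to appending that curve to $\mathbf c$.*
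3. ([16]) *Attach a 1-handle to $S$ and append a curve running once over it. This operation, called* stabilization, *adds a cancelling pair of Weinstein handles and positively stabilizes the open book.*
4. ([15], [11, §4], [5]) *After stabilizations, any given Legendrian link in the boundary is Legendrian isotopic to a link on a page, whose components are nonzero in the homology of the page.*

**Lemma 2.2.** *A grading of $E(S;\mathbf c)$ induces a framing $\phi$ of $S$ with $\phi(c_i)=0$ for all $i$. The grading is determined by $\phi$.*

*Proof.* Dividing a section of the canonical bundle by the differential of the projection gives a nowhere zero form on each regular fiber. Near a critical point the projection is $z_1z_2$, and the section is homotopic to $dz_1\wedge dz_2$. The induced form is then $\pm dz_1/z_1$, for which the vanishing cycle has winding number zero. Two gradings differ by an element of $H^1(E(S;\mathbf c);\mathbb Z)$, and this group injects into $H^1(S;\mathbb Z)$. ∎

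Take global holomorphic coordinates $(t,s)$ on $\mathbb C^2$, polynomials $A,B$ in these coordinates, and a bidisc $P=\{|t|\le a,\ |s|\le b\}$. Put
$$F=x^3+Ax+B,\qquad V=\{F=0\},\qquad \Delta=4A^3+27B^2 .$$
The projection $V\to\mathbb C^2$ is proper, and it is unbranched where $\Delta\neq0$. We call $(F,P)$ a *model* with *base coordinate* $t$ if the following hold.

- **(M1)** The part of $V$ over $P$ is connected, and $dF\ne0$ on it.
- **(M2)** $\Delta\neq0$ on $\{|t|\le a,\ |s|=b\}$.
- **(M3)** $t|_V$ has no critical point over $\{|t|=a,\ |s|\le b\}$.
- **(M4)** The critical points of $t|_V$ over $P$ are nondegenerate and have distinct values.

Then $t$ is a Lefschetz fibration on the part of $V$ over $P$. Its vanishing cycles are nonzero in homology, because $\mathbb C^3$ contains no compact curve. Theorem 2.1(1) applies after $|s|^2$ is perturbed to a strictly plurisubharmonic function.

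We round corners as follows. Let $\mathcal P$ be the convex set of smooth functions $\psi$ on $[0,\infty)$ with $\psi(0)=0$, $\psi(1)=1$, $\psi'>0$ and $\psi''\ge0$. It contains $\psi_k(y)=(e^{ky}-1)/(e^k-1)$. For large $k$ and then small $\varepsilon>0$, the rounded total space is the Stein domain
$$V[P]=V\cap\{\psi_k(|t|^2/a^2)+\psi_k(|s|^2/b^2)+\varepsilon|x|^2\le1\}.$$

Suppose that $A$ and $B$ vary in a small convex neighborhood, for uniform convergence on a fixed neighborhood of $P$. The same inequality then cuts out a family of graded Stein domains. We identify these by the resulting equivalences, which are unique up to isotopy.

**Lemma 2.3.** *If (M1)–(M3) hold, an arbitrarily small polynomial perturbation of $A$ and $B$ gives a model.*

*Proof.* Conditions (M1)–(M3) are open. Add $\alpha(s)x+\beta(s)$ to $F$, where $\alpha$ and $\beta$ have degree at most 3. The critical points of $t|_V$ are the solutions of $F=F_x=F_s=0$. Such a point is degenerate when $6xF_{ss}-F_{xs}^2=0$.

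At any given point, the perturbation changes $F,F_x,F_s,F_{xs},F_{ss}$ independently. So having a degenerate critical point there is a condition of codimension 4, while points depend on 3 parameters.

Two critical points with the same $t$ have different $s$, since a cubic has at most one multiple root. By Hermite interpolation, having critical points at a given such pair is a condition of codimension 6. These pairs depend on 5 parameters. Hence a generic perturbation satisfies (M4). ∎

The next section proves:

**Proposition 2.4.** *Let $W'$ be a connected graded Weinstein domain obtained from a connected domain $W$ by attaching Weinstein handles. Give $W$ the restricted grading. Let $(F,P)$ be a model, $f\colon W\to V[P]$ an equivalence, and $K\subset\mathbb C^2$ a compact set. Then there are a model $(F',P')$, with $P'=\{|t'|\le R,\ |s'|\le R\}$ in suitable coordinates, and an equivalence $f'\colon W'\to V'[P']$ such that:*

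1. *$A',B'$ are as close as we like to $A,B$ on a fixed neighborhood of $P$;*
2. *the part of $V'$ over $K\cup P$ lies in the interior of $V'[P']$;*
3. *$f'|_W$ is isotopic to $f$ in the interior of $V'[P']$;*
4. *for some $\varepsilon>0$, the ellipsoid $|t'|^2+|s'|^2+\varepsilon|x|^2=R^2$ is transverse to $V'$ and cuts out a nonsingular domain deformation equivalent to $V'[P']$.*

We first deduce the results of §1.

*Proof of Theorem 1.2.* Fix a trivialization of the canonical bundle of $X$ and a strictly plurisubharmonic Morse exhaustion. Let $W_0$ be a standard ball around a minimum. Let $W_1\subset W_2\subset\cdots$ be the components containing $W_0$ of an exhausting sequence of regular sublevel sets. Each $W_{n+1}$ is obtained from $W_n$ by attaching Weinstein handles.

The polynomial $F_0=x^3-s$ on the unit bidisc $P_0$ is a model whose fiber is a disc and which has no critical points. Its total space is a standard ball, which has only one grading. This gives an equivalence $f_0$ from $W_0$.

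Apply Proposition 2.4 repeatedly, taking for $K$ the ball of radius $n$ at the $n$-th step. We obtain models $(F_n,P_n)$ and equivalences $f_n$. Choose each approximation so close that two things hold. First, $A_n$ and $B_n$ converge on compact sets to entire functions $A$ and $B$. Second, for each $n$, all later terms and the limit lie in a convex neighborhood of $F_n$ in which the identifications above are defined and the open condition (2) persists.

The limit $V$ is then nonsingular and is exhausted by the domains $V_n=V[P_n]$. The maps $f_n\colon W_n\to V_n$ are equivalences, and $f_{n+1}|_{W_n}$ is isotopic to $f_n$. By isotopy extension we arrange inductively that $f_{n+1}$ extends $f_n$. Their union is the required diffeomorphism. ∎

*Proof of Theorem 1.4.* The residue form shows that $c_1=0$ is necessary. Conversely, apply Proposition 2.4 once, to the model $(F_0,P_0)$ and a standard ball in $W$. The function $F'$ is a polynomial in $(x,t',s')$, and a linear change of these coordinates takes the ellipsoid in (4) to the unit sphere. Adding a small generic constant to $F'$ removes any singular points outside the ball. ∎

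*Proof of Corollary 1.3.* Part (1) follows from Theorem 1.2. Gompf [18, §3] proved that an open oriented 4-manifold is homeomorphic to a Stein surface exactly when it is the interior of a handlebody with handles of index at most 2. He also proved that every homotopy class of almost complex structures is then realized. Such a handlebody has an almost complex structure with $c_1=0$ exactly when it is spin, which gives (2). Finally, uncountably many exotic $\mathbb R^4$'s are Stein [18, §3], and they have $c_1=0$. ∎

## 3 Attaching handles to a model

We keep the hypotheses of Proposition 2.4. Write $V[P]=E(S;\mathbf c)$, and let $\phi$ be the framing of $S$ induced by the residue form. We first extend this fibration abstractly to $W'$. We then realize the extension by a cubic equation, and finally enlarge the bidisc.

### 3.1 Lefschetz fibrations on $W'$

**Lemma 3.1.** *For every sufficiently large $g$ and every $e\in\mathbb Z_2$, there are a framed surface $(S',\phi')$ containing $(S,\phi)$ in its interior, a list $\mathbf c'$ of admissible curves on $S'$, and an equivalence $W'\to E(S';\mathbf c,\mathbf c')$ with the following properties.*

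1. *The grading of $W'$ induces $\phi'$, and the restriction of the equivalence to $W$ is isotopic to $f$.*
2. *$S'$ has genus $g$ and connected boundary, and $\operatorname{Arf}(\phi')=e$.*
3. *$S'\setminus\operatorname{int}S$ is connected and has genus at least 2.*

*Proof.* After cancelling 0-handles and reordering [9, Chapter 12], we may assume that $W'$ is obtained from $W$ by attaching 1-handles and then 2-handles. A Weinstein homotopy of $W$ extends to $W'$, since Gray's theorem carries the attaching spheres along. We may therefore assume that $W=E(S;\mathbf c)$, graded by $\phi$.

Add the 1-handles to $S$. Stabilize until the attaching link of the 2-handles lies on a page, and append its components to the list of vanishing cycles. By Theorem 2.1 the result is equivalent to $W'$, by a map whose restriction to $W$ is isotopic to the inclusion. Now stabilize along arcs joining different boundary components until the boundary of the fiber is connected.

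Two further operations are available. Each is a boundary connected sum with the neighborhood of a chain of curves, which are appended as vanishing cycles. Each is a sequence of stabilizations. By Lemma 2.2, the curves $d_i$ of the chain have $q(d_i)=1$.

- A chain $d_1,d_2$ raises the genus by 1 and changes the Arf invariant by 1.
- A chain $d_1,\dots,d_4$ raises the genus by 2 and changes the Arf invariant by 1. Indeed, $(d_1,d_2)$, $(d_1+d_3,d_4)$ is a symplectic basis, and $q(d_1+d_3)=0$.

For $k\ge2$ we can thus raise the genus by $k$ and change the Arf invariant by either $k$ or $k-1$. This gives (2).

The framing $\phi'$ induced by the grading extends $\phi$, and all vanishing cycles have winding number zero. They are nonzero in homology, and hence nonseparating because $\partial S'$ is connected.

The surface $S'$ is built from $S$ by adding a collar and 1-handles. So every component of $S'\setminus\operatorname{int}S$ meets $\partial S'$, and there is only one component. It contains the chains just added, which gives (3). ∎

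### 3.2 The Milnor fiber of $x^3+s^N$

Let $N\ge7$ be prime to 3. Let $\Lambda$ be the affine space of polynomials
$$\lambda=x^3+\alpha(s)x+\beta(s),\qquad \beta\text{ monic of degree }N,\quad \deg\alpha<2N/3 .$$
The curve $C_\lambda=\{\lambda=0\}$ is a triple cover of the $s$-line. Its discriminant has leading term $27s^{2N}$, so the branch points stay bounded when $\lambda$ does. Beyond the branch points the cover is connected, since this is so for $x^3+s^N$. We cut $C_\lambda$ off there.

Let $\Lambda^\circ$ be the connected open set of those $\lambda$ for which $0$ is a regular value. Over $\Lambda^\circ$ the curves form a bundle. Its fiber $S_N$ has genus $N-1$ and connected boundary. It has a framing $\phi_N$, given by the form $ds/\lambda_x$ or, dually, by the Hamiltonian vector field of $\lambda$.

**Theorem 3.2** [23]. *Consider an isolated plane curve singularity, not of type $A_n$ or $D_n$, whose Milnor fiber has genus at least 5. Frame the Milnor fiber by the Hamiltonian vector field. Then a nonseparating simple closed curve is a vanishing cycle of the versal deformation if and only if its winding number is zero.*

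The proof in [23] rests on the generating sets for stabilizers of framings found by Calderon and Salter [6]. We need the conclusion inside $\Lambda$.

**Lemma 3.3.** *Let $\lambda_0\in\Lambda^\circ$, and let $c$ be an admissible curve on $C_{\lambda_0}$. There are a holomorphic map $\delta$ from the closed unit disc to $\Lambda$, and a path in $\Lambda^\circ$ from $\lambda_0$ to $\delta(1)$, with the following property. The curves $C_{\delta(t)}$ form a Lefschetz fibration with one critical point, lying over $0$, and the path carries $c$ to its vanishing cycle.*

*Proof.* Transport in $\Lambda^\circ$ preserves $\phi_N$, so we may choose $\lambda_0$ freely. For small generic $\mu$ and $\nu$, the function $h=x^3+s^N+\mu x+\nu s$ is a Morsification of $x^3+s^N$. The polynomials $h-z$ lie in $\Lambda$. For small $z$ all their branch points are near $s=0$, so a regular level of $h$ is the Milnor fiber with a collar attached. Take $\lambda_0$ to be such a level.

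The geometric monodromy group of the singularity is generated by the loops around the critical values of $h$. Every vanishing cycle of the versal deformation is the image, under this group, of a vanishing cycle of $h$ [4]. Hence each of them is obtained from a path in the $z$-line ending on a small disc around a critical value.

The singularity $x^3+s^N$ is not of type $A_n$ or $D_n$, and its Milnor fiber has genus at least 6. By Theorem 3.2, $c$ is one of these vanishing cycles. ∎

Next we place the given model in $\Lambda$. Choose a slightly larger base disc $D=\{|t|\le a_1\}$ containing no new critical values. After rescaling $s$, we may choose $b<b_1<1<b_2$ so that $\Delta\ne0$ on $D\times\{b\le|s|\le b_2\}$. Put $P^+=D\times\{|s|\le b_1\}$. This is the fixed neighborhood in Proposition 2.4(1).

**Lemma 3.4.** *For large $N$ prime to 3, the polynomial $F+s^N$ defines a map $\gamma\colon D\to\Lambda$. The curves $C_{\gamma(t)}$ form the Lefschetz fibration $E(S_N;\mathbf c)$, which contains $E(S;\mathbf c)$ as the part $|s|\le b$. The framing $\phi_N$ restricts to $\phi$, and $S_N\setminus\operatorname{int}S$ is connected.*

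*Proof.* The degree conditions hold for large $N$. On $P^+$ the term $s^N$ tends to zero, so the fibration and its framing over $P$ are only slightly perturbed. We must exclude critical points with $t\in D$ and $|s|\ge b$. Such a point satisfies
$$F_x=0,\qquad F=-s^N,\qquad sF_s=NF .$$

On the compact set $\{F_x=0,\ t\in D,\ b\le|s|\le b_2\}$ we have $F\ne0$, because $\Delta\neq0$. Thus $sF_s/F$ is bounded there, and the third equation fails for large $N$.

On $\{F_x=0,\ t\in D,\ |s|\ge b_2\}$ we have $|F|\le C|s|^m$ for some $C$ and $m$. Since $b_2>1$, the second equation fails there for large $N$.

Finally, each component of $S_N\setminus\operatorname{int}S$ is a branched cover of an annulus in the $s$-line. It therefore meets the connected curve $\partial S_N$. ∎

### 3.3 New vanishing cycles

In this subsection we prove:

**Lemma 3.5.** *There are coordinates $(t',s')$ on $\mathbb C^2$, an integer $N$, and a polynomial $G(x,t',s')$ with $G(\cdot,t',\cdot)\in\Lambda$ for all $t'$, such that:*

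1. *$P^+\subset\{|t'|<1\}$, and the coefficients of $G$ are as close as we like to $A,B$ on $P^+$;*
2. *over $|t'|\le1$, the surface $Y=\{G=0\}$ is nonsingular, and $t'$ is a Lefschetz fibration on it with no critical value on the unit circle;*
3. *there is an equivalence from $W'$ to the total space of this fibration whose restriction to $W$ is isotopic to $f$.*

We use the classification of framings.

**Theorem 3.6** [24, Theorem 2.9]. *Let $T$ be a compact connected oriented surface of genus at least 2 with nonempty boundary. Fix a trivialization of the tangent bundle of $T$ along $\partial T$. The mapping class group of $T$ relative to $\partial T$ has at most two orbits on the relative homotopy classes of extensions of this trivialization.*

*Proof of Lemma 3.5.* Choose $N$ large enough for Lemma 3.4 and for the approximation, and so that Lemma 3.1 applies with $g=N-1$. Apply that lemma with $e=\operatorname{Arf}(\phi_N)$.

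We first identify the framed fibers. The complements of $\operatorname{int}S$ in $S'$ and in $S_N$ are connected. They have the same Euler characteristic, the same inner boundary, and one outer boundary component. So there is a diffeomorphism $S'\to S_N$ which is the identity on $S$. Call the common complement $T$.

The framings $\phi'$ and $\phi_N$ agree on $S$. They have the same winding number on the outer boundary, so we may assume that they agree on $\partial T$. By Theorem 3.6, the framings with this boundary value form at most two orbits under the mapping class group of $T$. The Arf invariant of the whole surface is constant on each orbit. It takes both values, as one sees by changing the framing on one handle of $T$. Hence it distinguishes the orbits.

We can therefore choose the diffeomorphism to take $\phi'$ to $\phi_N$. We now regard $\mathbf c'=(c'_1,\dots,c'_k)$ as a list of admissible curves on $S_N=C_{\gamma(t_0)}$, where $t_0\in\partial D$.

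Take disjoint closed discs $D_1,\dots,D_k$ outside $D$. Join them to $t_0$ by arcs whose interiors are disjoint from one another and from all the discs. Order the arcs so that they continue the system of vanishing paths for $\mathbf c$. Let $L$ be the union of $D$, the arcs and the discs. Extend $\gamma$ to $L$ by using, on the $i$-th arc and on $D_i$, the path and the disc that Lemma 3.3 gives for $c'_i$.

The extension is continuous on $L$ and holomorphic in its interior, and $\mathbb C\setminus L$ is connected. By Mergelyan's theorem, it is a uniform limit of polynomial maps $\mathbb C\to\Lambda$. Replace $\gamma$ by a close approximation. The nondegenerate critical points persist, since they lie over the interior of $L$. By compactness, no other singular curve appears over $L$.

Choose a Jordan domain $U\supset L$ with real analytic boundary, so thin that no other singular curve appears over $\overline U$. The family over $\overline U$ is then $E(S_N;\mathbf c,\mathbf c')$, and it contains $V[P]$ as the subfibration $E(S;\mathbf c)$. By Lemma 3.1, Theorem 2.1(1) and Lemma 2.2, it receives an equivalence from $W'$ which extends $f$ up to isotopy.

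Let $h$ be a conformal map from $U$ to the unit disc. It extends across the boundary. Approximate $\gamma\circ h^{-1}$ near the closed unit disc by a polynomial map to $\Lambda$, and let $G$ be the corresponding polynomial.

The map $j(t,s)=(h(t),s)$ sends an open bidisc containing $P^+$ biholomorphically onto a product of simply connected plane domains, which is a Runge domain. By the Andersén–Lempert theorem [3], a biholomorphism from a convex domain onto a Runge domain is a locally uniform limit of automorphisms of $\mathbb C^2$. Choose an automorphism $\Theta$ close to $j$ near $P^+$, and take $(t',s')=\Theta(t,s)$ as the new coordinates. Then (1) holds. Statements (2) and (3) hold because all these approximations can be made arbitrarily close. ∎

### 3.4 Enlarging the bidisc

From now on we write $(t,s)$ for the coordinates of Lemma 3.5. Let $R$ be a large integer, let $\psi\in\mathcal P$, and let
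$$(\tau,r)\in\big([0,1]\times\{1\}\big)\cup\big(\{1\}\times[1,R]\big).$$
Put
$$\sigma=s-\tau t^R,\qquad u=|\sigma|^2/R^2,\qquad v=|t|^2/r^2,\qquad \rho=\psi(u)+\psi(v).$$
Let $Z=\{G=G_x=0\}$ be the ramification locus of $Y\to\mathbb C^2$. Choose $0<\eta<1$ so that $Y$ is nonsingular over $|t|\le1+\eta$, and so that $t|_Y$ has no critical point over the annulus $\mathcal A=\{1-\eta\le|t|\le1+\eta\}$.

**Lemma 3.7.** *For all sufficiently large $R$, the following hold for every $\psi,\tau,r$.*

1. *$Y$ is nonsingular on $\{\rho\le1\}$, and $1$ is a regular value of $\rho|_Y$.*
2. *For $\tau=1$, the set $Z\cap\{|\sigma|\le R\}$ lies in $\{|t|<1+\eta\}$, and $\sigma|_Y$ has no critical point with $|\sigma|=R$.*

*Proof.* Choose a real vector field $\xi$ on the part of $Y$ over $\mathcal A$ with $\xi t=t$. The discriminant of $G$ has constant leading coefficient in $s$. Hence there are $C\geq1$ and $m$, independent of $R$, such that on $Z$:

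- $|s|\le C$ for $|t|\le1+\eta$;
- $|s|\le C|t|^m$ for $|t|\ge1$;
- $|\xi s|\le C$ over $\mathcal A$.

If $\tau=1$ and $|t|\ge1+\eta$, then on $Z$ we have $|\sigma|\ge|t|^m(|t|^{R-m}-C)>R$ for large $R$. This is the first assertion of (2). If $\tau<1$, then $r=1$, and $\rho\le1$ forces $|t|\le1$. So $Z\cap\{\rho\le1\}$ always lies over $|t|<1+\eta$. Since singular points of $Y$ belong to $Z$, there are none in $\{\rho\le 1\}$.

Off $Z$, the functions $(t,\sigma)$ are local coordinates on $Y$. So $d\sigma\ne0$ there, and $d\rho\neq0$ where $\rho=1$. It remains to examine points of $Z$.

If $|t|\le1-\eta$, then $|\sigma|\le C+1<R$, and $u+v<1$ for large $R$. By convexity $\psi(y)\le y$ on $[0,1]$, so $\rho=1$ implies $u+v\ge1$. Hence only points over $\mathcal A$ matter for either statement.

At such a point,
$$\xi\sigma=\xi s-R\tau t^R=\xi s+R(\sigma-s).$$
Therefore
$$\xi u\ \ge\ \frac2R\,|\sigma|\,(|\sigma|-2C)\ \ge\ -\frac{2C^2}{R},\qquad \xi v=2v>0 .$$
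If $|\sigma|>2C$, both derivatives are positive. Then $\xi\rho>0$ and $\xi\sigma\neq0$. For $R>2C$ this completes the proof of (2).

If $|\sigma|\le2C$ and $\rho=1$, then $u\le\frac12\le v$ for large $R$. Hence $\psi'(u)\le\psi'(v)$, and
$$\xi\rho=\psi'(u)\,\xi u+2v\,\psi'(v)\ \ge\ \psi'(v)\Big(1-\frac{2C^2}{R}\Big)>0 .\qquad ∎$$

*Proof of Proposition 2.4.* The function $\rho+\varepsilon|x|^2$ is strictly plurisubharmonic on $\mathbb C^3$. Let $(\psi,\tau,r)$ run through a compact family, and take $\varepsilon>0$ small. By Lemma 3.7, the sets
$$Y(\psi,\tau,r)=Y\cap\{\rho+\varepsilon|x|^2\le1\}$$
form a family of graded Stein domains.

For large $k$, the domain $Y(\psi_k,0,1)$ is the total space in Lemma 3.5. The old domain lies over a compact set $\{|t|\le r_0,\ |s|\le b_0\}$ with $r_0<1$. On that set,
$$u+v\le (b_0+1)^2/R^2+r_0^2<1$$
for large $R$. So the old domain stays in the interior of every member of the family. Moving $(\tau,r)$ from $(0,1)$ to $(1,R)$ thus gives an equivalence $W'\to Y(\psi_k,1,R)$ which extends $f$ up to isotopy.

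Now define
$$F'(x,t,s)=G(x,t,s+t^R),\qquad P'=\{|t|\le R,\ |s|\le R\}.$$
The shear $(x,t,s)\mapsto(x,t,s-t^R)$ takes $Y$ to $V'$, and $Y(\psi_k,1,R)$ to $V'[P']$. By Lemma 3.7, the pair $(F',P')$ satisfies (M1)–(M3) *with $s$ as the base coordinate*. We apply Lemma 2.3 and exchange the names of the two coordinates to obtain a model.

As $R\to\infty$, the shear tends to the identity on compact subsets of $\{|t|<1\}$. Together with Lemma 3.5, this gives (1) and (3).

For large $R$, the set $K\cup P$ lies in $\{|t|\le R/2,\ |s|\le R/2\}$. Since $\psi_k(1/4)\le 1/4$, statement (2) follows for small $\varepsilon$.

Finally, join $\psi_k$ to the function $\psi(y)=y$ by a segment in $\mathcal P$. This deforms $V'[P']$ through Stein domains to the part of $V'$ inside an ellipsoid. A sufficiently small perturbation in Lemma 2.3 preserves this deformation, and (4) follows. ∎

## References

[1] S. Akbulut, B. Ozbagci, *Lefschetz fibrations on compact Stein surfaces*, Geom. Topol. 5 (2001).

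[2] A. Alarcón, F. J. López, *Proper holomorphic embeddings of Riemann surfaces with arbitrary topology into $\mathbb C^2$*, J. Geom. Anal. 23 (2013).

[3] E. Andersén, L. Lempert, *On the group of holomorphic automorphisms of $\mathbb C^n$*, Invent. Math. 110 (1992).

[4] V. I. Arnold, S. M. Gusein-Zade, A. N. Varchenko, *Singularities of differentiable maps II*, Birkhäuser (1988).

[5] J. Breen, K. Honda, Y. Huang, *The Giroux correspondence in arbitrary dimensions*, arXiv:2307.02317.

[6] A. Calderon, N. Salter, *Framed mapping class groups and the monodromy of strata of abelian differentials*, J. Eur. Math. Soc. 25 (2023).

[7] R. Casals, D. Pancholi, F. Presas, *The Legendrian Whitney trick*, Geom. Topol. 25 (2021).

[8] M. Černe, F. Forstnerič, *Embedding some bordered Riemann surfaces in the affine plane*, Math. Res. Lett. 9 (2002).

[9] K. Cieliebak, Y. Eliashberg, *From Stein to Weinstein and back*, AMS Colloq. Publ. 59 (2012).

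[10] Y. Eliashberg, M. Gromov, *Embeddings of Stein manifolds of dimension $n$ into the affine space of dimension $3n/2+1$*, Ann. of Math. 136 (1992).

[11] J. Etnyre, *Lectures on open book decompositions and contact structures*, Clay Math. Proc. 5 (2006).

[12] J. Etnyre, R. Furukawa, *Braided embeddings of contact 3-manifolds in the standard contact 5-sphere*, J. Topol. 10 (2017).

[13] O. Forster, *Plongements des variétés de Stein*, Comment. Math. Helv. 45 (1970).

[14] F. Forstnerič, M. Slapar, *Stein structures and holomorphic mappings*, Math. Z. 256 (2007).

[15] E. Giroux, *Géométrie de contact: de la dimension trois vers les dimensions supérieures*, Proc. ICM, Beijing (2002).

[16] E. Giroux, J. Pardon, *Existence of Lefschetz fibrations on Stein and Weinstein domains*, Geom. Topol. 21 (2017).

[17] J. Globevnik, B. Stensønes, *Holomorphic embeddings of planar domains into $\mathbb C^2$*, Math. Ann. 303 (1995).

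[18] R. Gompf, *Handlebody construction of Stein surfaces*, Ann. of Math. 148 (1998).

[19] S. Hirose, *On diffeomorphisms over surfaces trivially embedded in the 4-sphere*, Algebr. Geom. Topol. 2 (2002).

[20] D. Johnson, *Spin structures and quadratic forms on surfaces*, J. London Math. Soc. 22 (1980).

[21] S. Lisi, J. Van Horn-Morris, C. Wendl, *On symplectic fillings of spinal open book decompositions I*, arXiv:1810.12017.

[22] A. Loi, R. Piergallini, *Compact Stein surfaces with boundary as branched covers of $B^4$*, Invent. Math. 143 (2001).

[23] P. Portilla Cuadrado, N. Salter, *Vanishing cycles, plane curve singularities and framed mapping class groups*, Geom. Topol. 25 (2021).

[24] O. Randal-Williams, *Homology of the moduli spaces and mapping class groups of framed, $r$-Spin and Pin surfaces*, J. Topol. 7 (2014).

[25] L. Rudolph, *Algebraic functions and closed braids*, Topology 22 (1983).

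[26] L. Rudolph, *Some 3-dimensional transverse $\mathbb C$-links*, Geom. Topol. Monogr. 19 (2015).
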